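\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\jz}{\langle z\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title{Failure of lens rigidity on asymptotically conic surfaces\\ of angle less than $2\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that no asymptotically conic metric on the plane with cone angle less than $2\pi$ is determined by its scattering map and renormalized lengths. Every such metric has non-isometric conformal deformations, depending on arbitrarily many parameters, which leave these data unchanged. Its geodesic X-ray transform has infinite-dimensional kernel on functions with any prescribed polynomial decay. In particular, we obtain non-trapping, non-isometric scattering metrics with the same lens data which are smooth up to the boundary at infinity and agree there to any prescribed order. The recent rigidity and injectivity theorems for compact non-trapping surfaces therefore do not extend to this setting. The deformations are flows of dispersionless Novikov--Veselov type, which we solve in weighted Sobolev spaces.
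\end{abstract}

\section{Introduction}

We study whether a Riemannian metric on the plane can be recovered from the behavior of its geodesics at infinity. For $c>0$, let
\[
g_c=dr^2+r^2dy^2,\qquad r>R,\quad y\in\R/2\pi c\,\Z,
\]
be the end of the flat cone of angle $2\pi c$, on which $w=re^{iy}$ is a local Euclidean coordinate. We say that a function or tensor is $\cO(r^{-a})$ if, for every $j$, the derivatives of order $j$ of its components in such coordinates are bounded by $C_jr^{-a-j}$. An \emph{asymptotically conic plane of angle $2\pi c$} is a smooth complete surface $(M,g)$, diffeomorphic to $\R^2$, in which the complement of a compact set is identified with this end so that $g-g_c=\cO(r^{-\varepsilon})$ for some $\varepsilon>0$. It is \emph{non-trapping} if $r\to\infty$ at both ends of every geodesic.

Let $\gamma$ be a unit speed geodesic escaping in both directions, and let $\eta=g(\dot\gamma,\partial_y)$ be its angular momentum. Set
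\[
(y_\pm,\eta_\pm)=\lim_{t\to\pm\infty}(y,\eta),\qquad
L_g(\gamma)=\lim_{t\to\infty}\big(2t-r(\gamma(t))-r(\gamma(-t))\big).
\]
The \emph{lens data} consist of the scattering map $(y_-,\eta_-)\mapsto(y_+,\eta_+)$ and the renormalized length $L_g$. The limits exist when $\varepsilon>1$. They also exist for Melrose's \emph{scattering metrics} \cite{Me}, whose coefficients are smooth on the compactification $\overline M$ with boundary defining function $\rho=1/r$. This is the class for which Guillarmou, Lassas and Tzou \cite{GLT} introduced these data and the corresponding inverse problem. Linearizing in a conformal class leads to the X-ray transform
\[
If(\gamma)=\int_\R f(\gamma(t))\,dt .
\]
Angles less than $2\pi$ are those of surfaces with positive total curvature. They also arise in classical scattering at zero energy: a negative potential behaving like $-|x|^{-a}$, $0<a<2$, has a Jacobi metric with $c=1-a/2$.

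On compact manifolds with boundary, lens rigidity was proved for simple surfaces by Pestov and Uhlmann \cite{PU}, and under a convex foliation condition in dimension at least three by Stefanov, Uhlmann and Vasy \cite{SUV}. It can fail when geodesics are trapped \cite{CK}. On surfaces, conjugate points make the X-ray transform unstable \cite{MSU}, but they do not destroy uniqueness. Indeed, Stefanov \cite{St} recently proved that every compact non-trapping surface with strictly convex boundary is lens rigid and has injective X-ray transform; see also \cite{TT} for the linear statement. In the asymptotically conic case, \cite[Theorem 1.1]{GLT} shows that $I$ is injective on $\rho^kC^\infty(\overline M)$, $k>2$, for non-trapping surfaces \emph{without conjugate points}, and the same paper proves a deformation rigidity result in negative curvature. Injectivity is also known on Cartan--Hadamard manifolds under decay assumptions \cite{LRS}, and near infinity in dimension at least three under a condition on the link \cite{VZ}. Excluding conjugate points is a strong restriction here, since it rules out all angles less than $2\pi$, as well as all non-flat asymptotically Euclidean metrics; see \cite{GMT} and \cite[\S 2.3]{GLT}.

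\smallskip
Since conjugate points are now allowed in the compact theory, two questions remain for non-trapping asymptotically conic surfaces: $(i)$ is $I$ injective on functions of sufficiently fast polynomial decay, and $(ii)$ do the lens data determine the metric? We answer both in the negative, for \emph{every} asymptotically conic plane of angle less than $2\pi$. The kernel of $I$ on functions which are $\cO(r^{-N})$ is infinite-dimensional for each $N$ (Theorem \ref{thm:linear}), and the metric has non-isometric deformations with constant lens data, depending on as many parameters as we wish (Theorem \ref{thm:main}). After an arbitrarily small compactly supported change of the metric, the deformations can be made to decay to any prescribed order (Theorem \ref{thm:fast}). For exactly conic ends of angle $2\pi/q$, with $q\ge2$ an integer, they are smooth on $\overline M$ (Theorem \ref{thm:smooth}). This gives counterexamples within the class of \cite{GLT} (Corollary \ref{cor}). The restriction on the angle cannot be removed from Theorem \ref{thm:linear}, as is shown by the flat plane and by the non-positively curved examples of \cite{GLT}.

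The simplest instance of the mechanism is the following. In a global isothermal coordinate $z=x_1+ix_2$ we have $g=e^{2\lambda}|dz|^2$, with $e^\lambda\sim|z|^{c-1}$. The momentum $g(\dot\gamma,\partial_{x_1})$ has derivative $\partial_{x_1}\lambda$ along $\gamma$, and it tends to zero at both ends when $c<1$. Hence $I(\partial_{x_1}\lambda)=0$. This element of the kernel only translates the metric, but polynomials of higher degree in the momenta produce non-trivial ones.

The algebra behind these polynomials is known. They generate the dispersionless limit \cite{Kr} of the Novikov--Veselov hierarchy \cite{VN}, which Konopelchenko and Moro \cite{KM} interpreted as a family of deformations of the eikonal equation. In quantum scattering on the Euclidean plane, the Novikov--Veselov flows multiply the fixed-energy amplitude by an explicit phase \cite{Gr}; see \cite{GN} for non-uniqueness in that problem. What we prove is that the dispersionless flows exist for smooth asymptotically conic data, that their effect on the lens data disappears when $c<1$, and that their behavior at infinity can be controlled. We do not decide the case of angles at least $2\pi$ with conjugate points, nor that of metrics agreeing to infinite order at infinity.

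\paragraph{Outline.} Section \ref{sec:prelim} sets up coordinates (Sec.~\ref{sec:geom}) and weighted spaces (Sec.~\ref{sec:spaces}), constructs solutions of finite degree to transport equations (Sec.~\ref{sec:finite}), and settles the linear problem (Sec.~\ref{sec:kernel}). The deformations are constructed in Section \ref{sec:deform}, and Section \ref{sec:infinity} deals with their decay and smoothness at infinity. The existence theorem for the underlying evolution equation is proved in Appendix \ref{sec:app}.

\section{Preliminaries and the linear problem}\label{sec:prelim}

Throughout, $(M,g)$ is an asymptotically conic plane with $0<c<1$, and $\delta:=1/c-1>0$. Trapped geodesics are allowed, and $I$ is then defined on the geodesics which escape in both directions.

\subsection{Geometry of the end and of the unit circle bundle}\label{sec:geom}

Write $\partial=\partial_z$, $\db=\partial_{\bar z}$ and $\jz=(1+|z|^2)^{1/2}$. Let $\cS^{-a}$ be the space of smooth functions on $\C$ with $|D^\alpha h|\le C_\alpha\jz^{-a-|\alpha|}$ for all $\alpha$.

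\begin{lemma}\label{lem:iso}
There are $\mu\in(0,1)$ and a diffeomorphism $z:M\to\C$ such that
\[
g=e^{2(\lambda_c+\psi_0)}|dz|^2,\qquad \lambda_c:=(c-1)\log\jz,\qquad \psi_0\in\cS^{-\mu}.
\]
A smooth function is $\cO(r^{-a})$ if and only if it belongs to $\cS^{-ca}$, and the vector fields $\partial,\db$ are $\cO(r^{-\delta})$.
\end{lemma}

\begin{proof}
In the coordinate $\zeta=(cr)^{1/c}e^{iy/c}$ we have $g_c=|\zeta|^{2c-2}|d\zeta|^2$, and the Beltrami coefficient $k$ of $g$ is a symbol of order $-c\varepsilon$. Fix $0<\mu<\min(c\varepsilon,1)$. In the coordinate $1/\zeta$, the Beltrami coefficient is $C^\mu$ and vanishes at the origin. By the Korn--Lichtenstein theorem, the conformal structure extends to the sphere $M\cup\{\infty\}$, with a $C^{1,\mu}$ isothermal chart at $\infty$. Uniformization gives a holomorphic coordinate $z:M\to\C$, which we normalize so that $z=\zeta+O(|\zeta|^{1-\mu})$. Interior estimates for
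\[
(\partial_{\bar\zeta}-k\partial_\zeta)(z-\zeta)=k
\]
on rescaled dyadic annuli show that $z-\zeta$ is a symbol of order $1-\mu$. All the assertions follow.
\end{proof}

Consider any metric $n|dz|^2$, with $n=e^{2\lambda}$. In the coordinates $(z,\theta)$ on its unit circle bundle, the geodesic vector field is
\[
X=e^{-\lambda}\big(e^{i\theta}\partial+e^{-i\theta}\db+i(e^{i\theta}\partial\lambda-e^{-i\theta}\db\lambda)\partial_\theta\big).
\]
We identify unit vectors with unit covectors $\xi$, and introduce the complex momentum $P=2\xi(\db)=e^{\lambda+i\theta}$. Then $P\overline P=n$ and $nXP=\db n$, while $nXb=P\partial b+\overline P\,\db b$ for a function $b(z)$. Therefore
\begin{equation}\label{eq:X}
nX(bP^k)=(\partial b)P^{k+1}+(n\db b+kb\,\db n)P^{k-1},
\end{equation}
which is the splitting of $X$ due to Guillemin and Kazhdan \cite{GK}.

Finally, the $g$-Hessian of $r^2$ is $2g+O(r^{-\varepsilon})$. A geodesic starting far enough out with $\dot r>0$ therefore escapes to infinity, with $r$ growing linearly.

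\subsection{Weighted spaces and a right inverse for $\partial$}\label{sec:spaces}

For an integer $s\ge0$ and $\beta\in\R$, let $H^s_\beta$ be the Hilbert space with norm
\[
\|h\|_{s,\beta}^2=\sum_{|\alpha|\le s}\int_\C\jz^{2(\beta+|\alpha|-1)}|D^\alpha h|^2\,dx,
\]
and let $H^\infty_\beta=\bigcap_sH^s_\beta$. The space $C_c^\infty$ is dense in $H^s_\beta$, and multiplication by an element of $\cS^{-a}$ maps $H^s_\beta$ to $H^s_{\beta+a}$. The operator
\[
Th(z)=\frac1\pi\int_\C\frac{h(z')}{\bar z-\bar z'}\,dx'
\]
satisfies $\partial Th=h$. We will use the following standard facts; compare \cite{LM}.

\begin{lemma}\label{lem:spaces}
\begin{enumerate}
\item[(a)] If $|\alpha|\le s-2$, then $|D^\alpha h|\le C\jz^{-\beta-|\alpha|}\|h\|_{s,\beta}$. We have $\cS^{-\beta'}\subset H^\infty_\beta\subset\cS^{-\beta}$ for $\beta'>\beta$, and the inclusion $H^{s+1}_{\beta+1}\subset H^s_\beta$ is compact.
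\item[(b)] If $s\ge2$ and $|\alpha|+|\alpha'|\le s$, then
\[
\|D^\alpha h\,D^{\alpha'}h'\|_{0,\beta+\beta'+|\alpha|+|\alpha'|}\le C\big(\|h\|_{s,\beta}\|h'\|_{2,\beta'}+\|h\|_{2,\beta}\|h'\|_{s,\beta'}\big).
\]
\item[(c)] If $s\ge1$, then $\|h\|_{s,\beta}\le C(\|\partial h\|_{s-1,\beta+1}+\|h\|_{0,\beta})$ whenever the right-hand side is finite.
\item[(d)] Let $s\ge1$, and let $\beta>0$ not be an integer. If $h\in H^{s-1}_{\beta+1}$ and $\int\bar z^lh\,dx=0$ for all integers $0\le l<\beta-1$, then $\|Th\|_{s,\beta}\le C\|h\|_{s-1,\beta+1}$. There is no moment condition when $\beta<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a term on a fixed disk, $\|h\|^2_{s,\beta}$ is equivalent to $\sum_{j\ge0}2^{2j\beta}\|h(2^j\cdot)\|^2_{H^s}$, the norms being taken on a fixed annulus. Thus (a), (b) and (c) follow from the Sobolev, Rellich, Moser and interior elliptic estimates on that annulus.

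For $0<\beta<1$, the kernel $|z|^{\beta-1}|z-z'|^{-1}|z'|^{-\beta}$ defines a bounded operator on $L^2(\C)$ \cite{SW}. Hence $T:H^0_{\beta+1}\to H^0_\beta$ is bounded, and (c) gives (d). If $j<\beta<j+1$, the moment conditions imply $\bar z^jTh=T(\bar z^jh)$, and we apply the previous case to $h$ and to $\bar z^jh$.
\end{proof}

Fix $0<\nu<\min(\mu,2-2c)$, and abbreviate $\|\cdot\|_s=\|\cdot\|_{s,\nu}$. Both $\psi_0$ and $\jz^{2c-2}$ belong to $H^\infty_\nu$. To a real function $\psi\in H^3_\nu$ we associate
\[
\lambda=\lambda_c+\psi,\qquad n=e^{2\lambda}=\jz^{2c-2}e^{2\psi}.
\]
We call a map $G$ \emph{tame into $H^s_\beta$} if, for every $s\ge3$, it is real-analytic from the real functions in $H^s_\nu$ to $H^s_\beta$, is Lipschitz on bounded sets, and satisfies
\[
\|G(\psi)\|_{s,\beta}\le C(1+\|\psi\|_s),
\]
with $C$ depending only on $s$ and on a bound for $\|\psi\|_3$. Maps tame into $H^{s-1}_\beta$ are defined in the same way. By Lemma \ref{lem:spaces}(b), products of tame maps are tame, with the sum of the weights and the lower of the two regularities. The same estimate, applied to the power series, shows that $e^{2\psi}-1$ is tame into $H^s_\nu$. Hence so is $n$.

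\subsection{Solutions of finite degree to transport equations}\label{sec:finite}

Let $m\ge3$ be odd, and let $k$ run over $1,3,\dots,m$. Consider
\begin{equation}\label{eq:u}
u=\Re\sum_kb_kP^k .
\end{equation}
By \eqref{eq:X}, $Xu$ is independent of $\theta$ if and only if, with $b_{m+2}=0$,
\begin{equation}\label{eq:chain}
\partial b_k+n\db b_{k+2}+(k+2)b_{k+2}\db n=0,\qquad k=1,3,\dots,m.
\end{equation}
In that case $nXu=\Re\db(nb_1)$, and $\sum b_kP^k$ is a holomorphic integrating factor, in the sense of \cite{SU}, with finitely many Fourier modes.

Let $\cT$ be the space of complex vectors $\tau=(\tau_1,\tau_3,\dots,\tau_m)$ with $\tau_1=0$. We solve \eqref{eq:chain} downwards from $k=m$ by setting
\begin{equation}\label{eq:b}
b_k=\tau_k-T\big(n\db b_{k+2}+(k+2)b_{k+2}\db n\big).
\end{equation}
By induction and Lemma \ref{lem:spaces}(d), each $b_k-\tau_k$ is linear in $\tau$ and tame into $H^s_\nu$. The function $u=u(\tau,\psi)$ so defined solves
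\begin{equation}\label{eq:F}
Xu=-F(\tau,\psi),\qquad F(\tau,\psi):=-\Re\big(\db b_1+2b_1\db\lambda\big).
\end{equation}
The function $F$ is real-linear in $\tau$. Since $\tau_1=0$ and $\db\lambda_c\in\cS^{-1}$, it is tame into $H^{s-1}_{\nu+1}$.

\begin{lemma}\label{lem:inj}
For $\psi=\psi_0$ we have $|u|\le Cr^{-\delta}$ on the end, and $IF(\tau,\psi_0)=0$. The map $\tau\mapsto F(\tau,\psi_0)$ is injective on $\cT$.
\end{lemma}

\begin{proof}
The $b_k$ are bounded and $|P|=O(r^{-\delta})$, which gives the bound on $u$. The function $F$ is $O(r^{-1/c})$, so it is integrable along escaping geodesics, and integrating \eqref{eq:F} gives $IF=0$.

If $F=0$, then $u$ is constant along geodesics, so it vanishes on all outward pointing vectors far enough out. Since $u$ is a trigonometric polynomial on each fiber, all the $b_k$ vanish for large $|z|$. Thus $\tau_k=\lim_{z\to\infty}b_k=0$.
\end{proof}

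\subsection{The kernel of the X-ray transform}\label{sec:kernel}

Faster decay of $F$ requires finitely many linear conditions on $\tau$, and their number does not grow with $m$.

\begin{lemma}\label{lem:moments}
Given $N>0$, there is an integer $K$, independent of $m$, and there are linear maps $\cM(\psi):\cT\to\C^K$, real-analytic in $\psi\in H^3_\nu$, with the following property. If $\psi\in H^\infty_\nu$ and $\cM(\psi)\tau=0$, then $F(\tau,\psi)=\cO(r^{-N})$. The bounds are uniform when $\tau$ is bounded and $\psi$ is bounded in every $H^s_\nu$.
\end{lemma}

\begin{proof}
Choose $A>\max(1,cN)$ so that none of the numbers $\beta_k=A-k(1-c)$, $k\ge1$ odd, is an integer. Since $n=\jz^{2c-2}e^{2\psi}$, the map
\[
b\longmapsto n\db b+(k+2)b\,\db n
\]
sends $H^s_{\beta_{k+2}}$ to $H^{s-1}_{\beta_k+1}$ when $\psi\in H^s_\nu$ and $s\ge3$. Choose $\chi_l\in C_c^\infty$ with $\int\bar z^j\chi_l\,dx=\delta_{jl}$ for $0\le j,l\le A$.

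We define $\tilde b_k\in H^s_{\beta_k}$ downwards, starting from $\tilde b_{m+2}=0$. If $\beta_k<0$, constants belong to $H^s_{\beta_k}$, and we take $\tilde b_k=b_k$. If $\beta_k>0$, we put
\[
G_k=n\db\tilde b_{k+2}+(k+2)\tilde b_{k+2}\db n,\qquad
\cM_{kl}=\int\bar z^lG_k\,dx,\qquad
\tilde b_k=-T\Big(G_k-\sum_l\cM_{kl}\chi_l\Big),
\]
where $0\le l<\beta_k-1$. The integrals are bounded functionals on $H^0_{\beta_k+1}$. By Lemma \ref{lem:spaces}(d), $\tilde b_k$ is linear in $\tau$ and tame into $H^s_{\beta_k}$.

Let $\cM(\psi)\tau$ be the list of all $\tau_k$ and $\cM_{kl}$ with $\beta_k>0$. Its length is bounded in terms of $A$ and $c$. If it vanishes, comparison with \eqref{eq:b} gives $\tilde b_k=b_k$ for all $k$. Then $b_1\in\cS^{-\beta_1}$, and $F\in\cS^{-\beta_1-1}\subset\cS^{-cN}$.
\end{proof}

\begin{theorem}\label{thm:linear}
Let $(M,g)$ be an asymptotically conic plane of angle less than $2\pi$. For every $N>1$, the space of smooth functions $f=\cO(r^{-N})$ with $If=0$ is infinite-dimensional.
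\end{theorem}

\begin{proof}
By Lemmas \ref{lem:inj} and \ref{lem:moments}, $\ker\cM(\psi_0)$ injects into this space. Its complex dimension is at least $(m-1)/2-K$, and $m$ is arbitrary.
\end{proof}

\section{Deformations with constant lens data}\label{sec:deform}

We now integrate these infinitesimal deformations by solving $\dot\psi=F(\tau,\psi)$, that is, $\dot n=-2\Re\db(nb_1)$. From here on, $t$ denotes the deformation parameter. For $m=3$, the system \eqref{eq:chain} reduces to $\partial b_1=-3\tau_3\db n$, and we recover the dispersionless Novikov--Veselov equation.

Since $F$ loses a derivative, existence requires an energy estimate, which is given in the appendix. For use in Section \ref{sec:infinity}, we allow the parameter to depend on $\psi$.

\begin{proposition}\label{prop:flow}
Let $\cB$ be a ball around $\psi_0$ in $H^3_\nu$, and let $\Pi$ be a smooth, Lipschitz map from $\cB$ to the linear operators on $\cT$. Let $E\subset\cT$ be a real subspace on which $\Pi(\psi_0)$ is the identity. For all small $\tau\in E$, the problem
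\begin{equation}\label{eq:flow}
\dot\psi=F(\Pi(\psi)\tau,\psi),\qquad\psi(0)=\psi_0,
\end{equation}
has a solution $\psi^\tau\in C^\infty([0,1];H^\infty_\nu)$ which remains in $\cB$. For every $s$, $\|\dot\psi^\tau\|_{s,\nu+1}\le C_s|\tau|$. Moreover,
\begin{equation}\label{eq:strict}
\|\psi^\tau(1)-\psi^{\tau'}(1)-F(\tau-\tau',\psi_0)\|_2\le C(|\tau|+|\tau'|)\,|\tau-\tau'|.
\end{equation}
\end{proposition}

A diffeomorphism $\Phi:S^*_gM\to S^*_{g'}M$ of unit cotangent bundles which intertwines the geodesic flows will be called a \emph{conjugacy trivial at infinity} if, with $\eta=\xi(\partial_y)$,
\[
r\circ\Phi-r\to0,\qquad y\circ\Phi-y\to0,\qquad\eta\circ\Phi-\eta\to0\qquad\text{uniformly as }r\to\infty.
\]
Such a map matches the escaping geodesics of $g$ with those of $g'$. The limits $y_\pm$, $\eta_\pm$ and $L$ exist for a geodesic exactly when they exist for its image, and they are then equal. So $g$ and $g'$ have the same lens data, and $g'$ is non-trapping if $g$ is.

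\begin{theorem}\label{thm:main}
Let $(M,g)$ be an asymptotically conic plane of angle $2\pi c<2\pi$, and let $d\ge1$. There is a family of smooth metrics $g_\tau=e^{2\varphi_\tau}g$, parametrized by a ball around $0$ in $\R^d$ and continuous in the $C^\infty$ topology, with $\varphi_0=0$ and $\varphi_\tau=\cO(r^{-1/c})$, such that:
\begin{enumerate}
\item[(i)] the geodesic flows of $g$ and $g_\tau$ are related by a smooth conjugacy trivial at infinity, so that all the $g_\tau$ have the same lens data;
\item[(ii)] for each $\tau'$, the set of $\tau$ for which $g_\tau$ is isometric to $g_{\tau'}$ has Hausdorff dimension at most $3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $m$ large, a subspace $E\subset\cT$ of real dimension $d$, and $\Pi=\mathrm{Id}$. The argument applies equally to any $\Pi$ and $E$ as in Proposition \ref{prop:flow}. Put $\varphi_\tau=\psi^\tau(1)-\psi_0$. These functions are bounded in every $H^s_{\nu+1}$, so
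\begin{equation}\label{eq:decay}
\varphi_\tau=\cO(r^{-(1+\nu)/c}).
\end{equation}
Continuity in $\tau$ follows from \eqref{eq:strict} by interpolation.

\smallskip
{\bf Step 1: construction of the conjugacy.} We use the usual isotopy argument, as in \cite{GK}. Fix $\tau$, write $\psi=\psi^\tau(t)$, and let $H_t=e^{-\lambda}|P|$ be the norm on $T^*M$ of the metric at time $t$. Then $\dot H_t=-\dot\psi H_t$. Extend $u(\Pi(\psi)\tau,\psi)$ from $\{H_t=1\}$ to the function
\[
U_t=\Re\sum_kb_kP^kH_t^{1-k}
\]
on $T^*M\setminus0$, which is homogeneous of degree one. Denote Hamiltonian vector fields by $X_{H_t}$ and $X_{U_t}$. By \eqref{eq:F}, \eqref{eq:flow} and homogeneity, $X_{H_t}U_t=-\dot\psi H_t$. Therefore
\[
\dot H_t+X_{U_t}H_t=\dot H_t-X_{H_t}U_t=0.
\]
It follows that the flow $\Phi_t$ of the time-dependent field $X_{U_t}$ satisfies $H_t\circ\Phi_t=H_0$ wherever it is defined.

\smallskip
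{\bf Step 2: behavior at infinity.} Use local Euclidean coordinates $x$ on the cone, with dual coordinates $\xi$. The $b_k$ are $\cO(1)$, uniformly in $t$. By Lemma \ref{lem:iso}, $P$ is a linear function of $\xi$ with coefficients $\cO(r^{-\delta})$. Hence, on $\{H_t=1\}$,
\[
|\partial_\xi U_t|\le Cr^{-\delta},\qquad|\partial_xU_t|\le Cr^{-1-\delta}.
\]
The base point moves at bounded speed and $H_t$ is conserved, so trajectories exist on all of $[0,1]$, forwards and backwards. Thus $\Phi_1$ is a symplectic diffeomorphism of $T^*M\setminus0$ with $H_1\circ\Phi_1=H_0$, and it intertwines the two geodesic flows.

On unit covectors, $\Phi_1$ changes $x$ by $O(r^{-\delta})$ and $\xi$ by $O(r^{-1-\delta})$. It therefore changes $r=|x|$ and $\eta=x_1\xi_2-x_2\xi_1$ by $O(r^{-\delta})$, and $y$ by $O(r^{-1-\delta})$. This proves (i).

\smallskip
{\bf Step 3: isometries.} Since $E$ is finite-dimensional, Lemma \ref{lem:inj} provides a disk $D\subset\C$ such that $\sup_D|F(\tau,\psi_0)|\ge C^{-1}|\tau|$ on $E$. Write $g_\tau=e^{2\lambda_\tau}|dz|^2$. By \eqref{eq:strict} and Lemma \ref{lem:spaces}(a), on a small enough ball we have
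\begin{equation}\label{eq:bilip}
|\tau-\tau'|\le C\sup_D|\lambda_\tau-\lambda_{\tau'}|.
\end{equation}
An isometry $\Lambda$ from $g_\tau$ to $g_{\tau'}$ is a conformal or anticonformal bijection of $\C$, so it has the form $az+b$ or $a\bar z+b$. Both conformal factors are asymptotic to $|z|^{2c-2}$, which forces $|a|^{2c}=1$. Hence $\Lambda$ is a Euclidean isometry and $\lambda_\tau=\lambda_{\tau'}\circ\Lambda$.

For fixed $\tau'$, \eqref{eq:bilip} shows that $\tau$ is a locally Lipschitz function of $\Lambda$. Since $\Lambda$ ranges over a subset of a three-dimensional Lie group, (ii) follows.
\end{proof}

\begin{remark}\label{rem:ray}
If $d\ge5$, the radial projection of the set of $\tau\ne0$ with $g_\tau$ isometric to $g$ has measure zero in the unit sphere. Along almost every ray from the origin, no other member of the family is therefore isometric to $g$.
\end{remark}

\begin{remark}
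The hypothesis $c<1$ is what makes $P$ decay in Step 2. For $c=1$, the function $u$ would tend to the trigonometric polynomial $\Re\sum\tau_ke^{ik\theta}$, and the conjugacy would not be trivial at infinity.
\end{remark}

\section{Decay and smoothness at infinity}\label{sec:infinity}

\subsection{Decay of arbitrary order}

To obtain fast decay, we must keep the conditions of Lemma \ref{lem:moments} satisfied along the flow. This is possible wherever $\cM$ has maximal rank.

\begin{theorem}\label{thm:fast}
Let $(M,g)$ be an asymptotically conic plane of angle less than $2\pi$, and let $N,d\ge1$. There is $\chi\in C_c^\infty(M)$ such that, for all small enough $\ell\ne0$, Theorem \ref{thm:main} holds for the metric $e^{2\ell\chi}g$ with $\varphi_\tau=\cO(r^{-N})$.
\end{theorem}

\begin{proof}
Choose $m$ with $(m-1)/2\ge K+d$. The set of $\psi\in H^3_\nu$ at which $\cM(\psi)$ attains its largest rank is open and non-empty. By density, it contains $\psi_0+\chi$ for some real $\chi\in C_c^\infty$. A minor of that size of $\cM(\psi_0+\ell\chi)$ is then an analytic function of $\ell\in\R$ which does not vanish at $\ell=1$. So the rank is maximal for all small $\ell\ne0$.

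Fix such an $\ell$, and replace $\psi_0$ by $\psi_0+\ell\chi$. On a small ball $\cB$ around $\psi_0$ the rank is constant, and the orthogonal projection $\Pi(\psi)$ onto $\ker\cM(\psi)$ is smooth and Lipschitz. Choose $E\subset\ker\cM(\psi_0)$ of real dimension $d$, and carry out the proof of Theorem \ref{thm:main} with this $\Pi$ and $E$. By Lemma \ref{lem:moments}, $\dot\psi=\cO(r^{-N})$ uniformly in $t$. Integrating in $t$ gives the result.
\end{proof}

\subsection{Smoothness up to the boundary}

Repeated inversion of $\partial$ in \eqref{eq:b} could introduce logarithms into the expansion of $g_\tau$ at infinity. We show that it does not when the initial end is an exact cone of angle $2\pi/q$. The proof uses a formal solution of the eikonal equation and its derivative in the spectral parameter, a standard device for dispersionless hierarchies \cite{TaTa}.

\begin{theorem}\label{thm:smooth}
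Suppose that $c=1/q$ for an integer $q\ge2$, and that $g=g_c$ for large $r$. Then the functions $\varphi_\tau$ constructed in Theorems \ref{thm:main} and \ref{thm:fast}, and the functions $F(\tau,\psi_0)$, belong to $\rho^3C^\infty(\overline M)$.
\end{theorem}

\begin{proof}
Take $R$ so large that the initial metric equals $g_c$ for $r>R$. The $q$-fold cover of the end is the planar domain $\{|w|>R\}$. In this proof, $\partial$, $\db$, $n$ and $b_k$ refer to the coordinate $w$. The form \eqref{eq:u} and the equation $Xu=-\dot\psi$ are invariant under holomorphic changes of coordinates. So \eqref{eq:chain} still holds, and
\begin{equation}\label{eq:ndot}
\dot n=-\db(nb_1)-\partial(n\bar b_1).
\end{equation}
Since $\delta=q-1\ge1$, we now have $b_k=\cO(r^{-1})$. Also $n=1+V$, where $V$ and its $t$-derivatives are $\cO(r^{-2})$, and $V=0$ at $t=0$. All bounds below are uniform in $t\in[0,1]$.

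\smallskip
{\bf Step 1: a formal eikonal.} Let $\kappa$ be a formal variable. We look for a series $\sigma=\sum_{j\ge1}\kappa^j\sigma_j(t,w)$ such that
\[
P:=\kappa^{-1}+\db\sigma,\qquad Q:=\kappa+\partial\sigma
\]
satisfy $PQ=n$. This means that
\[
\partial\sigma_1=V,\qquad
\partial\sigma_j=-\db\sigma_{j-2}-\sum_{i+l=j-1}\partial\sigma_i\,\db\sigma_l\quad(j\ge2),
\]
with $\sigma_0=0$. Multiply $V$ by a cutoff supported in $|w|>R$ and equal to one for $|w|>2R$, and solve these equations successively on $\C$ using $T$. By Lemma \ref{lem:spaces}, we obtain $\sigma_j\in H^\infty_{1/2}$, smooth in $t$ and zero at $t=0$. From now on we work on $|w|>2R$, where $PQ=n$.

\smallskip
{\bf Step 2: two first integrals.} Let $\cX=P\partial+Q\db$. Since $\partial P=\db Q$, we have $\cX P=\db n$ and $\cX Q=\partial n$. The computation giving \eqref{eq:X}, together with \eqref{eq:chain} and its conjugate, yields
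\[
\cX\sum_kb_kP^k=\db(nb_1),\qquad\cX\sum_k\bar b_kQ^k=\partial(n\bar b_1).
\]
Differentiating $PQ=n$ in $t$ gives $\cX\dot\sigma=\dot n$. Differentiating it in $\kappa$ gives $\cX\partial_\kappa(\kappa^{-1}\bar w+\kappa w+\sigma)=0$. In view of \eqref{eq:ndot}, $\cX$ annihilates both
\begin{equation}\label{eq:Y}
Y:=\dot\sigma+\sum_k\big(b_kP^k+\bar b_kQ^k\big)\qquad\text{and}\qquad W:=\bar w-\kappa^2w-\kappa^2\partial_\kappa\sigma .
\end{equation}

Write $Y=\sum_{j\ge-m}\kappa^jY_j$, where $Y_j=\cO(r^{-1/2})$. Since $\cX=\kappa^{-1}\partial+O(\kappa)$, the lowest coefficient satisfies $\partial Y_{-m}=0$. Thus $Y_{-m}=G_{-m}(\bar w)$, with $G_{-m}$ holomorphic and vanishing at infinity. The series $G_{-m}(W)$, defined by Taylor expansion at $\bar w$, is annihilated by $\cX$ and has coefficients $\cO(r^{-1})$. Subtracting $\kappa^{-m}G_{-m}(W)$ and repeating the argument, we get
\begin{equation}\label{eq:G}
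Y=\sum_{j\ge-m}\kappa^jG_j(W).
\end{equation}
Each $G_j$ is holomorphic, vanishes at infinity, and depends continuously on $t$.

\smallskip
{\bf Step 3: induction on the order of the expansion.} Say that a function is \emph{classical to order $a$} if it is a finite sum of terms $r^{-l}h_l(t,y)$, plus $\cO(r^{-a})$. Here $l\ge0$ is an integer, and $h_l$ is continuous in $t$ with values in $C^\infty(S^1)$. For $a>0$ these functions form an algebra, and applying $\partial$ or $\db$ raises the order by one.

All the $\sigma_j$ are classical to order $1/2$. Suppose that they are all classical to order $a$. By \eqref{eq:G}, each coefficient of $Y$ is a finite linear combination of products of some $G_j^{(i)}(\bar w)$ with $i$ factors chosen among $w$ and the $\sigma_l$. The function $G^{(i)}_j(\bar w)$ has a convergent Laurent expansion and is $O(r^{-1-i})$. Hence every $Y_j$ is classical to order $a+1$.

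The series $\dot\sigma$ and $Q^k$ contain only positive powers of $\kappa$. So the coefficient of $\kappa^{-k}$ in \eqref{eq:Y} reads
\[
Y_{-k}=b_k+\sum_{l>k}b_l\,p_{kl},
\]
where the $p_{kl}$ are polynomials in the $\db\sigma_j$. By descending induction on $k$, all the $b_k$ are classical to order $a+1$. By \eqref{eq:Y}, so are all the $\dot\sigma_j$. Since $\sigma_j=0$ at $t=0$, the $\sigma_j$ are classical to order $a+1$ as well.

It follows that $V=\partial\sigma_1$ and $\dot V$ are classical to every order, so they are smooth functions of $(\rho,y)$ up to $\rho=0$. The same holds for $\varphi_\tau=\frac12\log(1+V)|_{t=1}$. It also holds for $F(\tau,\psi_0)$, which equals $\frac12\dot V|_{t=0}$ for the flow with $\Pi=\mathrm{Id}$ and small $\tau$, and is linear in $\tau$. Both functions are $O(r^{-q(1+\nu)})$, hence vanish to order at least $q+1\ge3$.
\end{proof}

\begin{corollary}\label{cor}
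For every integer $N\ge3$, there is a non-trapping metric $g$ on $\R^2$, equal to the flat cone of angle $\pi$ outside a compact set, with the following properties.
\begin{enumerate}
\item[(i)] The kernel of $I$ on $\rho^NC^\infty(\overline M)$ is infinite-dimensional.
\item[(ii)] There is a continuous path of non-trapping scattering metrics $g_t=e^{2\varphi_t}g$, with $g_0=g$ and $\varphi_t\in\rho^NC^\infty(\overline M)$, all with the same scattering map and renormalized lengths, such that $g_t$ is not isometric to $g$ for any $t>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Start from $dr^2+h(r)^2d\vartheta^2$, $\vartheta\in\R/2\pi\Z$, where $h'>0$, $h=r$ near $0$, and $h=r/2$ for large $r$. The proper function $\int_0^rh$ has Hessian equal to $h'$ times the metric. It remains uniformly strictly convex after a small compactly supported perturbation, so the perturbed metric is non-trapping. Now apply Theorems \ref{thm:linear}, \ref{thm:fast} and \ref{thm:smooth}, together with Remark \ref{rem:ray}.
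\end{proof}

\begin{remark}
In \cite{GLT}, the lens data are read in coordinates in which the metric is in normal form. For $g_t$, these coordinates are $\rho(1+O(\rho^3))$ and $y+O(\rho^3)$; see \cite[\S 2.1]{GLT}. Using them in place of $(\rho,y)$ changes none of the limits $y_\pm$, $\eta_\pm$ and $L$.
\end{remark}

\appendix

\section{The evolution equation: proof of Proposition \ref{prop:flow}}\label{sec:app}

The Beurling-type operator $B=T\db$ is bounded on $H^s_\nu$ for $s\ge1$, and $\partial B=\db$. We first use it to isolate the part of $F$ which loses a derivative.

\begin{lemma}\label{lem:structure}
There is a finite sum decomposition
\[
F(\tau,\psi)=\Re\sum_{j\ge0}a_j\,\db B^j\psi+F_0,
\]
where the $a_j$ and $F_0$ are real-linear in $\tau$ and tame into $H^s_\nu$.
\end{lemma}

\begin{proof}
We show by descending induction that
\begin{equation}\label{eq:para}
\db b_k=\sum_{j\ge1}a_{kj}\,\db B^j\psi+R_k,
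\end{equation}
where the sum is finite, $a_{kj}$ is tame into $H^s_\nu$, and $R_k$ is tame into $H^s_{\nu+1}$. For $k=m$, all terms are zero.

Suppose that \eqref{eq:para} holds for $k+2$, and write $\equiv$ for equality modulo maps tame into $H^{s-1}_{\nu+2}$. A product of first derivatives of two maps tame into $H^s_\nu$ is $\equiv0$. Moreover,
\[
\db^2n=2n\db^2\psi+n\big(2\db^2\lambda_c+4(\db\lambda)^2\big)\equiv2n\db^2\psi .
\]
Applying $\db$ to \eqref{eq:chain} therefore gives
\[
\partial\db b_k\equiv-n\sum_{j\ge1}a_{k+2,j}\,\db^2B^j\psi-2(k+2)nb_{k+2}\,\db^2\psi .
\]
If $a$ is tame into $H^s_\nu$, then
\[
a\,\db^2B^j\psi=a\,\partial\db B^{j+1}\psi\equiv\partial\big(a\,\db B^{j+1}\psi\big).
\]
Set $a_{k1}=-2(k+2)nb_{k+2}$ and $a_{k,j+1}=-na_{k+2,j}$, and define $R_k$ by \eqref{eq:para}. Then $R_k$ is tame into $H^{s-1}_{\nu+1}$, and $\partial R_k\equiv0$. By Lemma \ref{lem:spaces}(c), $R_k$ is tame into $H^s_{\nu+1}$, which completes the induction.

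The lemma follows from \eqref{eq:F}, with $a_0=-2b_1$, $a_j=-a_{1j}$ for $j\ge1$, and $F_0=-\Re(R_1+2b_1\db\lambda_c)$.
\end{proof}

Each of these first order terms is skew-symmetric up to a bounded error. We write $(\cdot,\cdot)_s$ for the inner product of $H^s_\nu$, and $\omega_\alpha=\jz^{2(\nu+|\alpha|-1)}$ for its weights.

\begin{lemma}\label{lem:energy}
Let $s\ge3$, $j\ge0$ and $a,v\in H^\infty_\nu$, with $v$ real. Then
\[
\big|\big(\Re(a\,\db B^jv),v\big)_s\big|\le C\big(\|a\|_3\|v\|_s+\|a\|_s\|v\|_3\big)\|v\|_s .
\]
\end{lemma}

\begin{proof}
Fix $|\alpha|\le s$ and put $v_i=D^\alpha B^iv$, so that $\partial v_{i+1}=\db v_i$. The difference $D^\alpha(a\,\db B^jv)-a\,\db v_j$ is a sum of products of derivatives of $\nabla a$ and of $\db B^jv$, of total order $|\alpha|-1$. Lemma \ref{lem:spaces}(b), with $s-1$ in place of $s$, bounds its contribution as required.

It remains to estimate $\int\omega_\alpha a\,v_0\db v_j\,dx$. For $l\ge1$ we have
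\[
v_i\db v_l-v_{i+1}\db v_{l-1}=\db(v_iv_l)-\partial(v_{i+1}v_l).
\]
Summing over $i+l=j$ and adding $\db(v_0v_j)$ gives
\[
2v_0\db v_j=\db(v_0v_j)+\sum_{i=0}^{j-1}\big(\db(v_iv_{j-i})-\partial(v_{i+1}v_{j-i})\big).
\]
By Lemma \ref{lem:spaces}(a), $|\nabla(\omega_\alpha a)|\le C\|a\|_3\,\omega_\alpha$. Integrating by parts therefore bounds the integral by $C\|a\|_3\|v\|_s^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
We follow the mollifier method for symmetric hyperbolic systems \cite[Ch.~16]{Ta}.

\smallskip
{\bf Step 1: regularization.} Let $J=J_\ell$, $0<\ell\le1$, be convolution with a standard even mollifier supported in $|z|\le\ell$. On each $H^s_\beta$, these operators are uniformly bounded and converge strongly to the identity. For fixed $\ell$, $J$ maps $H^{s-1}_{\nu+1}$ to $H^s_\nu$. Hence
\[
\dot\psi=JF(\Pi(\psi)\tau,J\psi),\qquad\psi(0)=\psi_0,
\]
is an ordinary differential equation in $H^s_\nu$ for each $s\ge3$. By the tame bound on $F$, its solution exists in all these spaces for as long as it stays in $\cB$.

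For real $G\in H^\infty_{\nu+1}$ and $v\in H^\infty_\nu$, we have, uniformly in $\ell$,
\begin{equation}\label{eq:comm}
|(JG,v)_s-(G,Jv)_s|\le C\|G\|_{s-1,\nu+1}\|v\|_s .
\end{equation}
Indeed, the difference equals $\sum_{|\alpha|\le s}\int D^\alpha G\,[J,\omega_\alpha]D^\alpha v\,dx$. The kernels of $[J,\omega_\alpha]$ and $\nabla[J,\omega_\alpha]$ are supported in $|z-z'|\le\ell$ and bounded by $C\ell^{-2}\omega_\alpha(z)$. So \eqref{eq:comm} follows from Schur's test, after one integration by parts when $|\alpha|=s$.

\smallskip
{\bf Step 2: uniform bounds and existence.} We combine \eqref{eq:comm} with Lemmas \ref{lem:structure} and \ref{lem:energy}, applied to $J\psi$. As long as $\psi\in\cB$, this gives
\[
\frac{d}{dt}\|\psi\|_s^2\le C_s|\tau|\,(1+\|\psi\|_s^2),\qquad s\ge3,
\]
with $C_s$ independent of $\ell$. For $|\tau|\le1$ and $t\le1$, Gronwall's lemma bounds every $\|\psi\|_s$. The equation then gives $\|\dot\psi\|_{s,\nu+1}\le C_s|\tau|$ for every $s$. The case $s=3$ shows that, for small $\tau$, the solution stays in the ball of half the radius of $\cB$ up to time $1$.

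The inclusion $H^{s+1}_{\nu+1}\subset H^s_\nu$ is compact. By the Arzel\`a--Ascoli theorem applied to $\psi-\psi_0$, a subsequence converges in $C([0,1];H^s_\nu)$ for every $s$ as $\ell\to0$. The limit $\psi^\tau$ solves \eqref{eq:flow} and satisfies the same bounds. Differentiating the equation shows that it is smooth in $t$.

\smallskip
{\bf Step 3: dependence on $\tau$.} Let $v=\psi^\tau-\psi^{\tau'}$, and mark with a prime the coefficients of Lemma \ref{lem:structure} belonging to $\psi^{\tau'}$. Then
\[
\dot v=\Re\sum_ja_j\,\db B^jv+\Re\sum_j(a_j-a_j')\,\db B^j\psi^{\tau'}+F_0-F_0'.
\]
The coefficients are Lipschitz and $\|\psi^{\tau'}\|_4$ is bounded. So the terms after the first sum have $H^3_\nu$ norm at most $C(\|v\|_3+|\tau-\tau'|)$. Lemma \ref{lem:energy} with $s=3$ and Gronwall's lemma now give $\|v\|_3\le C|\tau-\tau'|$.

Finally, set $\mathcal F(\psi)\tau=F(\Pi(\psi)\tau,\psi)$. The map $\mathcal F$ is Lipschitz from $\cB$ to the real-linear maps $E\to H^2_\nu$, and
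\[
v(1)-F(\tau-\tau',\psi_0)=\int_0^1\Big[\big(\mathcal F(\psi^\tau)-\mathcal F(\psi_0)\big)(\tau-\tau')+\big(\mathcal F(\psi^\tau)-\mathcal F(\psi^{\tau'})\big)\tau'\Big]\,dt .
\]
Since $\|\psi^\tau-\psi_0\|_3\le C|\tau|$ and $\|v\|_3\le C|\tau-\tau'|$, estimate \eqref{eq:strict} follows.
\end{proof}

\end{document}
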